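# The computational threshold for independent sets in linear hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random-scan Gibbs sampler for the hard-core model on $k$-uniform linear hypergraphs with $n$ vertices and maximum degree $\Delta$. For fixed $k\ge3$ and large $\Delta$, we show that its spectral gap is of order at least $1/n$ whenever the fugacity satisfies $\Delta\lambda^{k-1}\le(1-\varepsilon)\mathrm e$. Approximate counting is NP-hard on the other side of $\mathrm e$. This locates the computational threshold, which exceeds the uniqueness threshold of the hypertree by a factor of $k-1$. For uniformly random independent sets and large $k$, we obtain the same gap when $\Delta\le(1/3-\varepsilon)2^k$, removing the factor of $k^2$ between the known algorithmic and hardness bounds. The proofs decompose a second-order Dirichlet form over the edges of the hypergraph. As an application, we find the logarithmic asymptotics of the probability that $G(m,c/\sqrt m)$ is triangle-free for all $c<\sqrt{\mathrm e}$.

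**Keywords:** approximate counting, Dirichlet form, Gibbs sampler, hard-core model, spectral gap.

## 1. Introduction

An independent set of a hypergraph is a set of vertices that contains no edge. Solutions of monotone CNF formulas and triangle-free graphs are two examples. The hard-core model gives an independent set $\sigma$ the weight $\lambda^{|\sigma|}$, and is usually simulated by the random-scan Gibbs sampler, also called Glauber dynamics.

For graphs of maximum degree $\Delta$, approximate counting is tractable below the uniqueness threshold of the regular tree and hard above it [26, 24, 25]. That threshold is asymptotic to $\mathrm e/\Delta$.

For $k$-uniform hypergraphs the situation is different. When $\lambda=1$, uniqueness on the hypertree persists up to degrees of order $2^k/k$. Yet Bezáková et al. [2] proved hardness for $\Delta\ge5\cdot2^{k/2}$, and Hermon, Sly and Zhang [12] matched this up to a constant factor. The hard instances have edges that share half of their vertices.

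This leaves the *linear* hypergraphs, in which two edges share at most one vertex. For these, rapid mixing was proved in [12] for $\Delta\le c\,2^k/k^2$, while Qiu and Wang [22] proved hardness for $\Delta>5\cdot2^{k-1}$. The hypertree threshold lies between the two bounds. We show that the computational threshold lies well above it.

- For fixed $k$ and $\Delta\to\infty$, the computational threshold is $\Delta\lambda^{k-1}=\mathrm e$, and the Gibbs sampler mixes rapidly up to it. Uniqueness on the hypertree already fails at $\Delta\lambda^{k-1}=\mathrm e/(k-1)$.
- For $\lambda=1$ and $k\to\infty$, the computational threshold is $\Delta=\Theta(2^k)$.
- The Gibbs sampler for $G(m,c/\sqrt m)$ conditioned to be triangle-free mixes rapidly for all $c<\sqrt{\mathrm e}\approx1.649$. We also compute the exponential rate of the conditioning event in this range.

Our approach resembles the method that Qin, Ju and Wang [21, Section 4] used for hybrid Gibbs samplers. They disintegrate a Dirichlet form according to the coordinates outside a block, apply a spectral bound for the inner chain on each fibre, and integrate. We take the edges as blocks and decompose twice, first the squared generator and then, following their method, the Dirichlet form of a discrete derivative. Linearity ensures that no term is charged to two blocks.

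We next describe related work. The bound of [12] is the best we know of for all linear hypergraphs. A perfect sampler and a deterministic algorithm in similar ranges appear in [23, 7]. For triangle-free graphs, Jenssen, Perkins, Potukuchi and Simkin proved rapid mixing for $c<1/\sqrt2$ [13]. They obtained the exponential rate for $c<\mathrm e^{-1/2}$ and showed that the rate has a singularity at a larger $c$ [14]. Their belief propagation approach [15] works up to the hypertree threshold, which here is $c=\sqrt{\mathrm e/2}$.

Several of our tools are borrowed. The expansion of the squared generator is the Bochner identity of [3]. It was used in [10] to pass the uniqueness threshold on random regular graphs, and in [5, 11, 17, 27] for colorings. The papers [10, 11] exploit the least eigenvalue of an adjacency matrix, as we do inside each edge. The method of [21] was combined with a squared generator in [8]. Our weights are modeled on the square-root potential of correlation decay proofs [18]. Their local averaging follows the local uniformity arguments of [6] and uses Stein's method for the Poisson law [4].

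Section 2 states the results, and Section 3 recalls the Bochner identity. Section 4 gives the decomposition. Sections 5 and 6 prove the two gap bounds. Section 7 treats triangle-free graphs, and Section 8 lists what remains open. The Appendix contains one technical proof.

## 2. Overview

### 2.1. The model and its Gibbs sampler

Throughout, $k\ge3$, and the hypergraph is $k$-uniform and linear, with vertex set $[n]$ and maximum degree at most $\Delta$. Edges are denoted by $E$. Let $\Omega$ be the family of independent sets, and let
$$\mu(\sigma)=\lambda^{|\sigma|}/Z,\qquad \sigma\in\Omega .$$
We write $\sigma+v$ for $\sigma\cup\{v\}$ and $\sigma-v$ for $\sigma\setminus\{v\}$. A vertex $v$ is *addable* to $\sigma$ if $v\notin\sigma$ and $\sigma+v\in\Omega$.

Let $P_v$ resample the state of $v$ from its conditional law. The Gibbs sampler has kernel $T=n^{-1}\sum_vP_v$. It is irreducible and positive semi-definite. We denote its spectral gap by $\operatorname{gap}(T)$.

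### 2.2. Summary of results

**Theorem 1.** *For $k\ge3$ and $\varepsilon\in(0,1)$ there is $\lambda_0>0$ with the following property. If $0<\lambda\le\lambda_0$ and $\Delta\lambda^{k-1}\le(1-\varepsilon)\mathrm e$, then $\operatorname{gap}(T)\ge\varepsilon/(4n)$.*

When $\Delta$ is large, the second condition on $\lambda$ implies the first. The constant $\mathrm e$ cannot be improved.

**Proposition 2.** *Fix $k\ge3$ and $D>\mathrm e$. For all large $\Delta$, and $\lambda=(D/\Delta)^{1/(k-1)}$, there is no fully polynomial randomized approximation scheme (FPRAS) for $Z$ on $k$-uniform linear hypergraphs of maximum degree $\Delta$, unless $\mathrm{NP}=\mathrm{RP}$.*

Proposition 2 is a short calculation with the construction of [22]. Our other main result concerns the uniform distribution.

**Theorem 3.** *For $\varepsilon\in(0,1/3)$ there is $k_0$ with the following property. If $k\ge k_0$, $\lambda=1$ and $\Delta\le(1/3-\varepsilon)2^k$, then $\operatorname{gap}(T)\ge\varepsilon/n$.*

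In both theorems $\min_\sigma\mu(\sigma)\ge(\lambda/(1+\lambda))^n$, so the mixing time is $O(\varepsilon^{-1}n^2\log(1+1/\lambda))$. The hypotheses survive the deletion of a vertex together with its edges. Such a deletion multiplies $Z$ by $\mu(v\notin\sigma)\ge1/2$. The usual reduction from counting to sampling [16] therefore gives an FPRAS for $Z$.

The gain over the hypertree has a simple source. The $k$ vertices of an edge interact as a complete graph. Correlation decay pays for its degree, which is $k-1$. A spectral argument pays only for its least eigenvalue, which is $-1$.

## 3. Preliminaries

Let $\Omega'\subseteq\Omega$ be nonempty and *down-closed*, that is, closed under taking subsets. Call $z$ addable to $\sigma$ *in $\Omega'$* if $z\notin\sigma$ and $\sigma+z\in\Omega'$. The birth–death chain on $\Omega'$ removes each present vertex at rate $1$ and adds each addable vertex at rate $\lambda$. Its generator is self-adjoint for the inner product
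$$\langle F,G\rangle=\sum_{\sigma\in\Omega'}\mu(\sigma)F(\sigma)G(\sigma),$$
which we do not renormalize. Its Dirichlet form is
$$\mathcal E(F)=\lambda\sum_{\sigma\in\Omega'}\ \sum_{z\text{ addable in }\Omega'}\mu(\sigma)\,[F(\sigma+z)-F(\sigma)]^2 .$$

For $\Omega'=\Omega$ the generator is $L=(1+\lambda)n(T-I)$. Testing on eigenfunctions shows that
$$\|Lf\|^2\ge\gamma\,\mathcal E(f)\ \text{ for all }f\quad\Longrightarrow\quad\operatorname{gap}(T)\ge\frac{\gamma}{(1+\lambda)n}.\tag{1}$$

For a vertex $u$, let $\Omega_u$ be the family of sets to which $u$ is addable. It is down-closed, and we mark its inner product, norm and Dirichlet form with the subscript $u$. For $f:\Omega\to\mathbb R$, define
$$f_u(\sigma)=f(\sigma+u)-f(\sigma),\qquad\sigma\in\Omega_u .$$
Then $\mathcal E(f)=\lambda\sum_u\|f_u\|_u^2$.

An ordered pair $(u,v)$ of distinct vertices is a *conflict* of $\sigma$ if both are addable to $\sigma$ but $\sigma+u+v\notin\Omega$. The following is the identity of [3] in our setting.

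**Lemma 4.** *For every $f$,*
$$\|Lf\|^2=\lambda\sum_u\big\{(1+\lambda)\|f_u\|_u^2+\mathcal E_u(f_u)\big\}+\lambda^2\sum_{\sigma\in\Omega}\mu(\sigma)\sum_{\text{conflicts }(u,v)}f_u(\sigma)f_v(\sigma).$$

*Proof.* Write $L=\sum_uL_u$ with $L_u=(1+\lambda)(P_u-I)$. The diagonal terms are $\|L_uf\|^2=(1+\lambda)\lambda\|f_u\|_u^2$.

For $u\ne v$, split $\langle L_uf,L_vf\rangle$ into fibres indexed by $\sigma\in\Omega$ with $u,v\notin\sigma$. There are three cases.

- If $u$ or $v$ is not addable to $\sigma$, one factor vanishes on the fibre.
- If $(u,v)$ is a conflict, the product vanishes except at $\sigma$, where it equals $\lambda^2f_u(\sigma)f_v(\sigma)$.
- Otherwise $\mu$ is a product measure on the four-point fibre, which contributes $\lambda^2\mu(\sigma)[f_u(\sigma+v)-f_u(\sigma)]^2$.

Summing gives the identity. ∎

## 4. Decomposition over edges

Let $\tau\in\Omega$ be disjoint from an edge $E$. Say that $E$ is *open* for $\tau$ if every vertex of $E$ is addable to $\tau$. Every other edge meets $E$ in at most one vertex. Hence, if $E$ is open, then $\tau\cup A\in\Omega$ for every proper subset $A$ of $E$.

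On such a fibre, a conflict occurs when exactly two vertices $u,v$ of $E$ are absent. We think of $v$ as a hole seen from $u$. The hole can move through configurations with three absent vertices. The next lemma uses the spectral gap of this inner chain.

**Lemma 5.** *Let $b_{uv}$ and $c_{u,vw}=c_{u,wv}$ be real numbers indexed by distinct elements of $E$. Put*
$$\bar b_u=\frac1{k-1}\sum_{v\ne u}b_{uv},\qquad Q=\sum_{u,v,w\text{ distinct}}(b_{uv}-c_{u,vw})^2 .$$
*Then, for every $\theta>0$,*
$$\sum_{u\ne v}b_{uv}b_{vu}\ge\sum_{u\ne v}\bar b_u\bar b_v-\theta\sum_u\bar b_u^2-\Big(\frac2\theta+\frac2{k-1}\Big)Q .$$

*Proof.* Let $\delta_{uv}=b_{uv}-\bar b_u$, and write $|\cdot|$ for the Euclidean norm. We have
$$(b_{uv}-c_{u,vw})^2+(b_{uw}-c_{u,vw})^2\ge\tfrac12(b_{uv}-b_{uw})^2 .$$
Summing over $u$ and unordered pairs $\{v,w\}$ gives $Q\ge\frac{k-1}2|\delta|^2$. Next,
$$\sum_{u\ne v}b_{uv}b_{vu}=\sum_{u\ne v}\bar b_u\bar b_v+2\sum_{u\ne v}\delta_{uv}\bar b_v+\sum_{u\ne v}\delta_{uv}\delta_{vu}.$$
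The middle term is at least $-2\sqrt{k-1}\,|\delta||\bar b|\ge-\theta|\bar b|^2-2Q/\theta$. The last is at least $-|\delta|^2\ge-2Q/(k-1)$. ∎

Call nonnegative numbers $(w_u)_{u\in E}$ *admissible* if
$$\sum_{u\ne v}b_ub_v+\sum_uw_ub_u^2\ge0\qquad\text{for all }b\in\mathbb R^E .$$
For example, $w\equiv1$ is admissible. For $E\ni u$ and $\sigma\in\Omega_u$, let
$$\rho_E(\sigma)=\frac{\lambda}{k-1}\,\mathbf 1\big(E\text{ is open for }\sigma\setminus E,\ |\sigma\cap E|=k-2\big).$$

**Theorem 6.** *Choose admissible weights $w^E(\tau)$ whenever $E$ is open for $\tau$. For $\theta>0$, define on $\Omega_u$*
$$W_u(\sigma)=\sum_{E\ni u}\rho_E(\sigma)\,\big[w^E_u(\sigma\setminus E)+\theta\big].$$
*Then, for every $f$,*
$$\|Lf\|^2\ge\lambda\sum_u\Big\{(1+\lambda)\|f_u\|_u^2-\langle W_u,f_u^2\rangle_u+\Big(1-\frac{2\lambda}\theta-\frac{2\lambda}{k-1}\Big)\mathcal E_u(f_u)\Big\}.$$

*Proof.* If $(u,v)$ is a conflict of $\sigma$, there is a unique edge $E$ containing $u$ and $v$. It satisfies $E\setminus\sigma=\{u,v\}$ and is open for $\sigma\setminus E$. Conversely, if $E$ is open for $\tau$, each ordered pair in $E$ gives such a conflict.

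For $E$ open for $\tau$, put
$$b_{uv}=f_u\big(\tau\cup(E\setminus\{u,v\})\big),\qquad c_{u,vw}=f_u\big(\tau\cup(E\setminus\{u,v,w\})\big).$$
The last term in Lemma 4 is then
$$\sum_{(E,\tau)}\lambda^k\mu(\tau)\sum_{u\ne v}b_{uv}b_{vu}.$$

The difference $b_{uv}-c_{u,vw}$ is the increment of $f_u$ when $w$ is added to $\tau\cup(E\setminus\{u,v,w\})$. By linearity, $u$ and $w$ determine $E$, so no increment occurs twice. Therefore
$$\sum_{(E,\tau)}\lambda^{k-1}\mu(\tau)\,Q(E,\tau)\le\lambda\sum_u\mathcal E_u(f_u).\tag{2}$$

Apply Lemma 5 on each fibre and then use admissibility. The resulting loss is $\sum_u(w_u+\theta)\bar b_u^2$, plus a multiple of $Q$ that is controlled by (2). By Jensen's inequality,
$$\sum_{(E,\tau)}\lambda^k\mu(\tau)\sum_{u\in E}(w_u+\theta)\bar b_u^2\le\sum_{(E,\tau)}\frac{\lambda^k\mu(\tau)}{k-1}\sum_{u\ne v}(w_u+\theta)b_{uv}^2=\lambda\sum_u\langle W_u,f_u^2\rangle_u .$$
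Substituting into Lemma 4 completes the proof. ∎

## 5. Uniform independent sets

Here $\lambda=1$. We bound $W_u$ by a second decomposition, this time of $\mathcal E_u$.

**Lemma 7.** *For every vertex $u$, every $\eta>0$ and every $F:\Omega_u\to\mathbb R$,*
$$\Big\langle\sum_{E\ni u}\rho_E,F^2\Big\rangle_u\le\frac{(1+\eta)\Delta}{2^{k-1}-1}\|F\|_u^2+\frac{2(1+1/\eta)}{k-1}\,\mathcal E_u(F).$$

*Proof.* Put $r=k-1$. Fix $E\ni u$ and a set $\tau$ for which $E$ is open. The sets $\sigma\in\Omega_u$ with $\sigma\setminus E=\tau$ correspond to the nonempty sets $A\subseteq E-u$ of absent vertices.

Let $\phi_j^2$ be the average of $F(A)^2$ over $|A|=j$. There are $m_j=r\binom{r-1}{j}$ pairs $A\subset A'$ with $|A|=j$ and $|A'|=j+1$. Let $d_j$ be the sum of $[F(A)-F(A')]^2$ over these pairs.

The two members of a uniformly chosen pair are uniform on their levels. The triangle inequality thus gives $|\phi_j-\phi_{j+1}|\le(d_j/m_j)^{1/2}$. Since $\sum_{j=1}^{r-1}1/m_j\le2/r$, for each $J\in\{1,\dots,r\}$ we get
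$$\phi_1^2\le(1+\eta)\phi_J^2+\frac{2(1+1/\eta)}r\sum_{j=1}^{r-1}d_j .$$
Averaging over $J$ with weights $\binom rJ/(2^r-1)$ replaces $\phi_J^2$ by $\sum_AF(A)^2/(2^r-1)$. The left side is the sum of $\rho_EF^2$ over the fibre.

Multiply by $\mu(\tau)$ and sum over $\tau$ and $E$. The sets $E-u$ are disjoint, so each term of $\mathcal E_u(F)$ is used at most once. ∎

*Proof of Theorem 3.* Apply Theorem 6 with $w\equiv1$ and $\theta=2+\varepsilon$, and Lemma 7 with $\eta=\varepsilon/3$. The coefficient of $\mathcal E_u(f_u)$ is
$$1-\frac2{2+\varepsilon}-O_\varepsilon(1/k),$$
which is positive for large $k$. The coefficient of $\|f_u\|_u^2$ is at least
$$2-\frac{2(1+\varepsilon/3)^2(1-3\varepsilon)}{1-2^{1-k}}\ge3\varepsilon$$
for large $k$. Now use (1). ∎

## 6. The threshold for fixed $k$

In this section $k$ and $\varepsilon$ are fixed, $\Delta\lambda^{k-1}\le(1-\varepsilon)\mathrm e$, and $\eta=\varepsilon/(16k)$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\lambda\to0$. They depend only on $k$ and $\varepsilon$.

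### 6.1. Choice of weights

**Lemma 8.** *If $t_u\in(0,2]$ for all $u\in E$, then the weights*
$$w_u=\frac1{2t_u}+\frac12\sum_{v\in E-u}t_v$$
*are admissible.*

*Proof.* The quadratic form equals $(\sum_ub_u)^2+\sum_u(w_u-1)b_u^2$. We may therefore assume that $w_u<1$ for some $u$. Put $t=t_u$ and $s=\sum_{v\ne u}t_v$, so that $s<2-1/t$.

Let $d=1-s(2-t)$. It is positive, because $(2-1/t)(2-t)=5-2(t+1/t)\le1$. For $v\ne u$,
$$2t_v(w_v-1)=1+t_v(t-2+s-t_v)\ge1-t_v(2-t)\ge d .$$
Hence $w_v>1$ for $v\ne u$, and
$$1+\sum_{v\ne u}\frac1{w_v-1}\le1+\frac{2s}d=\frac{1+st}d .$$
By the Cauchy–Schwarz inequality,
$$b_u^2\le\frac{1+st}d\Big[\Big(\sum_vb_v\Big)^2+\sum_{v\ne u}(w_v-1)b_v^2\Big].$$
It remains to check that $(1-w_u)(1+st)\le d$. Since $w_u=(1+st)/(2t)$, this reduces to $4st\le(1+st)^2$. ∎

Say that distinct vertices $v,y$ are *linked* in $\sigma$ if they lie in an edge whose other $k-2$ vertices belong to $\sigma$. Let $\deg_\sigma(v)$ count the vertices linked to $v$. Let $\deg_\sigma(v,z)$ count those linked to both $v$ and $z$. For $\sigma\in\Omega$, define
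$$V_v(\sigma)=\frac\lambda{k-1}\,\#\{y:\ y\text{ is linked to }v\text{ and addable to }\sigma\},\qquad t_v(\sigma)=\min\{V_v(\sigma)+\eta,\,2\}.$$
On $\Omega_u$ we have $V_u=\sum_{E\ni u}\rho_E$.

We apply Theorem 6 with $\theta=\sqrt\lambda$, and with $w^E(\tau)$ given by Lemma 8 for the numbers $t_v(\tau)$. For $E\ni u$, put
$$S_E(\sigma)=\sum_{v\in E-u}V_v(\sigma\setminus E),\qquad s_E(\sigma)=\sum_{v\in E-u}t_v(\sigma\setminus E)\le S_E(\sigma)+k\eta .$$
Then
$$W_u(\sigma)=\sum_{E\ni u}\rho_E(\sigma)\Big[\frac1{2t_u(\sigma\setminus E)}+\frac{s_E(\sigma)}2+\sqrt\lambda\Big].\tag{3}$$

Fix $u$ from now on. For functions $X,Y$ on $\Omega_u$, write $X\preccurlyeq Y$ if
$$\langle X-Y,F^2\rangle_u\le o(1)\,\big\{\|F\|_u^2+\mathcal E_u(F)\big\}\qquad\text{for all }F,$$
where the $o(1)$ is uniform in $F$, $u$ and the hypergraph. We will show that $W_u\preccurlyeq1-3\varepsilon/8$.

### 6.2. Typical configurations

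In the next lemma, two vertices are at distance one if they share an edge. The proof is in the Appendix.

**Lemma 9.** *For small $\lambda$, there are down-closed families $\mathcal G\subseteq\mathcal G'$ of subsets of $[n]$ with the following properties.*

*(i) If $\sigma\in\mathcal G$, then $\sigma+z\in\mathcal G'$ for every $z$.*

*(ii) If $\sigma\in\mathcal G'$, $1\le j\le k-2$, and $v\ne z$ are within distance $3$ of $u$, then*
$$\#\{E\ni v:|\sigma\cap(E-v)|\ge j\}=O(\lambda^{j+1-k}),\qquad\deg_\sigma(v)=O(\lambda^{-1}),\qquad\deg_\sigma(v,z)=O(\lambda^{-1/2}).$$

*(iii) On every down-closed $\Omega'\subseteq\Omega$, and for every $F$,*
$$\big\langle(1+\lambda\deg_\sigma(u))\mathbf 1_{\mathcal G^c},F^2\big\rangle\le O(\sqrt\lambda)\,\mathcal E(F)+\exp(-\lambda^{-1/3})\|F\|^2 .$$

Suppose that $v$ is within distance one of $u$, $\sigma\in\mathcal G'$, $\sigma+z\in\Omega$ and $z\ne v$. Then
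$$V_v(\sigma)=O(1),\qquad|V_v(\sigma+z)-V_v(\sigma)|=O(\sqrt\lambda).\tag{4}$$
Indeed, adding $z$ creates at most $k-2$ links at $v$. A vertex that ceases to be addable is either $z$ or linked to $z$. Finally, $\deg_\sigma(v,z)=0$ unless $z$ is within distance $3$ of $u$.

The next lemma turns detailed balance into the relation $\preccurlyeq$.

**Lemma 10.** *Let $\psi_z(\sigma)\ge0$ be given whenever $z$ is addable to $\sigma$ in $\Omega_u$. Put*
$$B(\sigma)=\lambda\sum_{z\text{ addable in }\Omega_u}\psi_z(\sigma),\qquad B'(\sigma)=\sum_{z\in\sigma}\psi_z(\sigma-z).$$
*Suppose that, on $\mathcal G'$, we have $\psi_z=O(\lambda)$ and $B,B'=O(1)$. Then $\mathbf 1_{\mathcal G}B\preccurlyeq\mathbf 1_{\mathcal G}B'$ and $\mathbf 1_{\mathcal G}B'\preccurlyeq\mathbf 1_{\mathcal G}B$.*

*Proof.* Replace $\psi_z(\sigma)$ by zero when $\sigma+z\notin\mathcal G'$. This does not change $B$ or $B'$ on $\mathcal G$, and it makes the assumed bounds hold everywhere. Since $\mu(\sigma+z)=\lambda\mu(\sigma)$,
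$$\langle B-B',F^2\rangle_u=\lambda\sum_{\sigma,z}\mu(\sigma)\psi_z(\sigma)\big[F(\sigma)^2-F(\sigma+z)^2\big].$$
By the Cauchy–Schwarz inequality, the square of this quantity is at most
$$\mathcal E_u(F)\cdot2\max\psi\cdot\langle B+B',F^2\rangle_u=O(\lambda)\,\mathcal E_u(F)\|F\|_u^2 .$$
Lemma 9(iii) removes the contribution of $\mathcal G^c$. ∎

### 6.3. Local equilibrium

Let $\chi=\chi(\sigma)$ equal $0$ when $V_u(\sigma)\le2-\eta$, equal $1$ when $V_u(\sigma)\ge2$, and be linear in $V_u(\sigma)$ in between. Put
$$g_E=\frac\chi4+\frac{s_E}2 .$$
By (4), both $g_E$ and $S_E$ are $O(1)$ on $\Omega_u\cap\mathcal G'$. There they change by $O(\sqrt\lambda)$ when one vertex is added or removed.

**Proposition 11.**
$$\mathbf 1_{\mathcal G}\sum_{E\ni u}\rho_E\,g_E\ \preccurlyeq\ \mathbf 1_{\mathcal G}\,\lambda^{k-1}\sum_{E\ni u}g_E\exp(-S_E).$$

*Proof.* *Step 1: emptying the edges.* For $0\le j\le k-2$, let $I_{E,j}(\sigma)$ be the indicator that $E$ is open for $\sigma\setminus E$ and $|\sigma\cap E|=j$. Put
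$$U_j=\lambda^{k-1-j}\binom{k-1}j^{-1}\sum_{E\ni u}I_{E,j}\,g_E .$$
Then $U_{k-2}=\sum_E\rho_Eg_E$. By Lemma 9(ii) and the bound on $\Delta$, each $U_j$ is $O(1)$ on $\mathcal G'$.

For $j\le k-3$ and $z\in E-u$ with $E\ni u$, take
$$\psi_z=\frac{\lambda^{k-2-j}}{(k-1-j)\binom{k-1}j}\,I_{E,j}\,g_E=O(\lambda).$$
The edge $E$ is determined by $z$. For all other $z$, take $\psi_z=0$.

When $I_{E,j}=1$, all $k-1-j$ absent vertices of $E-u$ are addable in $\Omega_u$. Hence $B=U_j$. Since $(k-1-j)\binom{k-1}j=(j+1)\binom{k-1}{j+1}$, we also have $B'=U_{j+1}+O(\sqrt\lambda)$ on $\mathcal G'$. Applying Lemma 10 for each $j$ gives
$$\mathbf 1_{\mathcal G}U_{k-2}\preccurlyeq\mathbf 1_{\mathcal G}U_0.\tag{5}$$

*Step 2: the chance that an edge is open.* For $\sigma\cap E=\emptyset$, let $N_E(\sigma)$ count the pairs $(v,E')$ with $v\in E-u$, $v\in E'$ and $E'-v\subseteq\sigma$. The edge $E$ is open exactly when $N_E=0$. So
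$$U_0=\lambda^{k-1}\sum\nolimits^*g_E\,\mathbf 1(N_E=0),$$
where $\sum^*$ runs over the edges $E\ni u$ that are disjoint from $\sigma$.

Let $Y_E(\sigma)$ be the set of $z\notin E$ that are addable in $\Omega_u$ and linked to exactly one vertex of $E-u$. Adding such a $z$ raises $N_E$ by one.

The number $(k-1)S_E/\lambda$ counts the pairs $(v,z)$ with $v\in E-u$ and with $z$ linked to $v$ and addable to $\sigma$. No such $z$ lies in $E$, since $\sigma\cap E=\emptyset$. If $z\notin Y_E$, then $z$ is also linked to another vertex of $E$, possibly $u$. Lemma 9(ii) therefore gives
$$\lambda|Y_E|=(k-1)S_E+O(\sqrt\lambda)\qquad\text{on }\mathcal G'.\tag{6}$$

Let $\beta(s,j)=\int_0^1x^j\exp(-sx)\,dx$. For $s\ge0$, both $\beta$ and $|\partial_s\beta|$ lie in $[0,1/(j+1)]$. Integration by parts gives
$$s\beta(s,j)-j\beta(s,j-1)=\mathbf 1(j=0)-\exp(-s),\tag{7}$$
where the second term is zero for $j=0$. Take
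$$\psi_z=\frac{\lambda^{k-1}}{k-1}\sum\nolimits^*\mathbf 1(z\in Y_E)\,g_E\,\beta(S_E,N_E).$$
Each contributing edge supplies a different vertex linked to $z$. Thus, on $\mathcal G'$, we have $\psi_z=O(\lambda^{k-1}\deg_\sigma(z))=O(\lambda)$. By (6),
$$B=\lambda^{k-1}\sum\nolimits^*g_E\,S_E\,\beta(S_E,N_E)+O(\sqrt\lambda).$$

Now suppose that $z\in\sigma$ and $z\in Y_E(\sigma-z)$. Then $N_E(\sigma-z)=N_E(\sigma)-1$, and $z$ lies in one of the sets $E'-v$ counted by $N_E(\sigma)$. There are at most $(k-1)N_E(\sigma)$ such $z$. By (4) and the bounds on $\beta$, on $\mathcal G'$,
$$B'\le\lambda^{k-1}\sum\nolimits^*g_E\,N_E\,\beta(S_E,N_E-1)+O(\sqrt\lambda).$$
In particular, $B$ and $B'$ are $O(1)$ there. Subtracting and using (7), we get
$$U_0\le\lambda^{k-1}\sum\nolimits^*g_E\exp(-S_E)+B-B'+O(\sqrt\lambda)\qquad\text{on }\mathcal G .$$
Lemma 10 and (5) finish the proof. ∎

### 6.4. Proofs of Theorem 1 and Proposition 2

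*Proof of Theorem 1.* By (3), $W_u=O(\lambda\deg_\sigma(u))$. Lemma 9(iii) then gives $\mathbf 1_{\mathcal G^c}W_u\preccurlyeq0$.

On $\mathcal G$, (4) lets us replace $t_u(\sigma\setminus E)$ by $t_u(\sigma)$ in (3), with a total error of $O(\sqrt\lambda)$. Moreover,
$$\frac{V_u}{2t_u}\le\max\Big\{\frac12,\frac{V_u}4\Big\}\le\frac{1-\chi}2+\frac{\chi V_u}4+\frac\eta4 .$$
Since $V_u=\sum_E\rho_E$, it follows that
$$W_u\le\frac{1-\chi}2+\frac\eta4+\sum_{E\ni u}\rho_E\,g_E+O(\sqrt\lambda)\qquad\text{on }\mathcal G .$$

For $\chi\in[0,1]$,
$$\max_{s\ge0}\Big(\frac\chi4+\frac s2\Big)\exp(-s)=\frac{\exp(\chi/2)}{2\mathrm e}\le\frac{1+\chi}{2\mathrm e}.$$
Using $s_E\le S_E+k\eta$ and $\Delta\lambda^{k-1}\le(1-\varepsilon)\mathrm e$, we obtain
$$\lambda^{k-1}\sum_{E\ni u}g_E\exp(-S_E)\le\frac{(1-\varepsilon)(1+\chi)}2+\frac{\mathrm ek\eta}2 .$$
Proposition 11 now yields
$$W_u\preccurlyeq1-\frac\varepsilon2+2k\eta=1-\frac{3\varepsilon}8 .$$

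In Theorem 6, the coefficient of $\mathcal E_u(f_u)$ is $1-O(\sqrt\lambda)$, so this term absorbs the error in $\preccurlyeq$. Hence $\|Lf\|^2\ge(3\varepsilon/8-o(1))\,\mathcal E(f)$, and (1) gives the theorem. ∎

*Proof of Proposition 2.* Take a $\Delta$-regular graph, and extend each of its edges by $k-2$ new vertices. The resulting hypergraph is linear and has maximum degree $\Delta$. Up to an explicit factor, its partition function is
$$\sum_S\lambda^{|S|}\kappa^{\,\#\{\text{graph edges inside }S\}},\qquad\kappa=1-\Big(\frac\lambda{1+\lambda}\Big)^{k-2},$$
where $S$ ranges over the vertex subsets of the graph.

This is an antiferromagnetic two-spin system, with tree recursion
$$R\mapsto\lambda\Big(\frac{1+\kappa R}{1+R}\Big)^{\Delta-1}.$$
Suppose that the derivative at the fixed point exceeds one in absolute value. Then, by the theorem of Sly and Sun [25] (see also [9]), the system has no FPRAS on $\Delta$-regular graphs unless $\mathrm{NP}=\mathrm{RP}$.

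Let $R\le\lambda$ be the fixed point, and put $y=(\Delta-1)(1-\kappa)R\le D$. The derivative has absolute value
$$\frac y{(1+R)(1+\kappa R)}=y+o(1).$$
The fixed point equation gives $y\exp(y)=D+o(1)$ as $\Delta\to\infty$. Since $D>\mathrm e$, the limit of $y$ exceeds one. ∎

## 7. Example: triangle-free graphs

Let the vertices of the hypergraph be the edges of $K_m$, and let its edges be the triangles. It is linear and $3$-uniform, with $\Delta=m-2$. For $\lambda=p/(1-p)$, the measure $\mu$ is the law of $G(m,p)$ conditioned to be triangle-free.

**Corollary 12.** *Let $0<c<\sqrt{\mathrm e}$ and $p=c/\sqrt m$. The Gibbs sampler for $\mu$ has spectral gap $\Omega(m^{-2})$. Moreover, if $\zeta=\zeta(c)$ solves $\zeta\exp(\zeta^2)=c$, then*
$$\lim_{m\to\infty}m^{-3/2}\log\mathbb P\big(G(m,p)\text{ is triangle-free}\big)=\frac\zeta2+\frac{\zeta^3}3-\frac c2 .$$

The formula is that of [14]. What is new is its range.

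*Proof.* The gap follows from Theorem 1, which also gives $\operatorname{Var}_\mu(F)=O(\mathcal E(F))$. Fix an edge $v$ of $K_m$, and let $x=\mu(v\in\sigma)$ and $t=\mathbb E_\mu V_v$. For edges $y,z$ of $K_m$ with a common endpoint, detailed balance gives
$$t=(m-2)\,\mu(y,z\in\sigma)=O(1).$$

*Concentration of $V_v$.* We have $\mathcal E(V_v)=\mathbb E_\mu\sum_{z\in\sigma}[V_v(\sigma)-V_v(\sigma-z)]^2$. Take $u=v$ in Lemma 9. Part (iii) with $F=1$ shows that $\mathcal G^c$ contributes $o(1)$. On $\mathcal G$, the term $z=v$ contributes $O(\lambda)$, and every other increment is $O(\sqrt\lambda)$ by (4).

The contribution to $V_v$ of each $y$ linked to $v$ is changed by at most four removals. These are the removal of $y$, of the edge that links $y$ to $v$, or of one of the two edges of a path blocking $y$. The absolute increments therefore sum to $O(1)$. Hence $\operatorname{Var}_\mu(V_v)=o(1)$.

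*The equation for $x$.* Let $N$ count the two-edge paths in $\sigma$ that join the endpoints of $v$. When $v\notin\sigma$, the count $N$ rises by one at rate $2V_v$ and falls by one at rate $2N$. Detailed balance and (7) give
$$\mathbb E_\mu\big[\mathbf 1(v\notin\sigma)\{\mathbf 1(N=0)-\exp(-t)\}\big]=\mathbb E_\mu\big[\mathbf 1(v\notin\sigma)\,(t-V_v)\,\beta(t,N)\big]=o(1).$$
Therefore $x=\lambda\,\mu(v\text{ is addable})=\lambda(\exp(-t)+o(1))$.

The degree $d$ of a vertex of $K_m$ in $\sigma$ satisfies $\mathcal E(d)=\mathbb E_\mu d=(m-1)x\to\infty$. The variance bound thus gives $\mathbb E_\mu[d(d-1)]\sim(mx)^2$, and so $t\sim mx^2$. Consequently $\sqrt m\,x\to\zeta(c)$.

*Integration.* We have $d\log Z/d\log\lambda=\binom m2x$ and $x\le\lambda$. By dominated convergence,
$$m^{-3/2}\log Z\to\frac12\int_0^c\zeta(a)\,\frac{da}a=\frac\zeta2+\frac{\zeta^3}3 .$$
The probability in question equals $(1-p)^{\binom m2}Z$. ∎

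## 8. Discussion

For $\lambda=1$ we have determined the order of the threshold but not its constant. Asymptotically, the ratio of the threshold degree to $2^k$ lies between $1/3$ and the value $5/2$ of [22]. In Section 6 the parameter $\theta$ tends to zero with $\lambda$. This is not possible when $\lambda=1$, so a sharp constant seems to require second differences involving two distinct edges.

Theorem 1 is asymptotic in $\Delta$ and does not give the threshold for a given small degree. Our mixing bounds are quadratic in $n$ for fixed parameters, whereas [12] obtains order $n\log n$ in its smaller range. Finally, Corollary 12 shows that the phase transition for triangle-free graphs cannot occur below $\sqrt{\mathrm e}$, but it does not locate the transition.

## Appendix: Proof of Lemma 9

We use Lyapunov functions in the manner of [1].

**The families.** We list families $\mathcal A_i$, each consisting of pairwise disjoint sets of a common size $r_i\in[1,2k]$. Each comes with a scale $M_i\ge\lambda^{-1/2}$ such that $|\mathcal A_i|\lambda^{r_i}\le M_i$. Below, $v\neq z$ range over the vertices within distance $3$ of $u$.

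(a) For $1\le j\le k-2$, take all $j$-subsets of the sets $E-v$ with $E\ni v$. The sets $E-v$ are disjoint, so these subsets split into $\binom{k-1}j$ families of at most $\Delta$ disjoint sets. Use the scale $3\lambda^{j+1-k}$.

(b) Consider the vertices $y\notin\{v,z\}$ for which there are distinct edges $E\supseteq\{v,y\}$ and $E'\supseteq\{z,y\}$. For each such $y$, take the set $(E\cup E')\setminus\{v,y,z\}$, which has size $2k-4$.

There are at most $k\Delta$ such $y$. By linearity, each vertex lies in at most $2k$ of the sets. They therefore split into $O(1)$ families of disjoint sets. Since $k\Delta\lambda^{2k-4}=O(1)$, the scale $\lambda^{-1/2}$ is valid.

The total number of families is $\lambda^{-O(1)}$. Let $X_i(\sigma)$ count the members of $\mathcal A_i$ contained in $\sigma$. Put $a=8k$ and $K=16a^{2k}$, and define
$$\mathcal G=\{X_i\le3KM_i\text{ for all }i\},\qquad\mathcal G'=\{X_i\le6KM_i\text{ for all }i\}.$$
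Both are down-closed. Adding a vertex raises each $X_i$ by at most one, which proves (i). Part (ii) follows from (a) and (b), since the only vertices $y$ omitted from (b) that can be linked to both $v$ and $z$ lie in the one edge through $v$ and $z$.

**Proof of (iii).** Let $L'$ be the birth–death generator on $\Omega'$. Let $L_0$ be the generator on all subsets of $[n]$, with no addition forbidden. If $h>0$ is increasing, then $L'h\le L_0h$, and hence
$$\langle-L_0h/h,F^2\rangle\le\langle-L'h,F^2/h\rangle\le\mathcal E(F).\tag{8}$$
The last step uses $(h_1-h_2)(F_1^2/h_1-F_2^2/h_2)\le(F_1-F_2)^2$ on each transition.

For $A\in\mathcal A_i$, put $j=|A\setminus\sigma|$ and $\varphi_A=(a\lambda)^j$. If $a\lambda\le1/2$, then
$$L_0\varphi_A\le\varphi_A\Big(-\frac{r_i-j}2+\frac ja\Big)\le-\frac{\varphi_A}4+(a\lambda)^{r_i}.$$
Let $H_i=\prod_{A\in\mathcal A_i}(1+\varphi_A)$. This function is increasing, and $\log H_i\ge X_i\log2$. Since the sets $A$ are disjoint and $\varphi_A\le1$,
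$$\frac{L_0H_i}{H_i}=\sum_A\frac{L_0\varphi_A}{1+\varphi_A}\le-\frac18\log H_i+a^{2k}M_i .$$

Put $G_i=H_i\exp(-2KM_i)$. Treating the cases $\log H_i\ge KM_i$ and $\log H_i<KM_i$ separately, we find
$$L_0G_i\le-\frac{G_i}{16}\max\{\log H_i,\,KM_i\}+\delta,\qquad\delta=\exp(-\lambda^{-1/2}).\tag{9}$$
If $X_i>3KM_i$, then $G_i\ge1$.

First take $h=1+\sum_iG_i$. By (9),
$$-L_0h/h\ge\tfrac12\lambda^{-1/2}\,\mathbf 1_{\mathcal G^c}-\lambda^{-O(1)}\delta .$$
Then (8) gives
$$\langle\mathbf 1_{\mathcal G^c},F^2\rangle\le2\sqrt\lambda\,\mathcal E(F)+\lambda^{-O(1)}\delta\|F\|^2 .\tag{10}$$

Next take $h=1+G_i$. By (9),
$$-L_0h/h\ge\frac{\log2}{32}\,X_i\,\mathbf 1(X_i>3KM_i)-\delta .$$
Then (8) gives
$$\big\langle\lambda X_i\mathbf 1(X_i>3KM_i),F^2\big\rangle\le O(\lambda)\big\{\mathcal E(F)+\delta\|F\|^2\big\}.\tag{11}$$

Finally, $\deg_\sigma(u)$ is the sum of the $k-1$ counts $X_i$ from (a) with $v=u$ and $j=k-2$, each with scale $3/\lambda$. Summing over these $i$,
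$$\lambda\deg_\sigma(u)\,\mathbf 1_{\mathcal G^c}\le O(1)\,\mathbf 1_{\mathcal G^c}+\sum_i\lambda X_i\mathbf 1(X_i>3KM_i).$$
Part (iii) follows from (10) and (11). ∎
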